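# The Stochastic Burgers Equation from Partial Exclusion Processes without the Gradient Condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study partial exclusion processes (PEPs) on a ring of $n$ sites with an asymmetry of order $n^{-1/2}$. Gonçalves, Hayashi and Sasada derived the stochastic Burgers equation (SBE) from PEPs on $\mathbb Z$ under the gradient condition, and showed that the natural product measures cease to be invariant when this condition fails. On the ring, we remove the gradient condition. Our first main result constructs a non-product measure, started from which the PEP is close in total variation to a stationary Markov chain for macroscopic times. Our second main result is that the density fluctuations converge to the SBE, with Green–Kubo coefficients, from the product measure or from any initial law contiguous to it. The jump rates need not be decomposable, and the asymmetry may depend on the configuration.

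## 1. Introduction

The weak KPZ universality conjecture predicts that the fluctuations of a weakly driven one-dimensional system with one conserved quantity solve the SBE
$$\partial_tu=D\Delta u-\Lambda\nabla u^2+\sqrt{2\chi D}\,\nabla\dot W,\tag{1.1}$$
where $\dot W$ is a space-time white noise.

For particle systems there are two main routes to (1.1). The first uses a microscopic Cole–Hopf transform [BG, CST] and needs special rates. The second identifies limit points as energy solutions [GJ, GuJ], which are unique [GP]. It has been applied to many gradient systems with explicit invariant measures; see [GJS, GHS] and, recently, [DS, Ga]. For PEPs with decomposable rates, Gonçalves, Hayashi and Sasada [GHS] proved that the gradient condition is equivalent to invariance of the product measures. A non-gradient PEP therefore loses both ingredients of the second route.

The closest result we know without explicit invariant measures or duality is due to Yang [Y]. He adds to the weakly asymmetric simple exclusion process on the ring a configuration-dependent drift of speed $n$. He predicts that at the critical speed $n^{3/2}$ the drift changes $\Lambda$, and explains why his method stops at $n^{5/4}$.

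Much more is known for *reversible* non-gradient systems: hydrodynamic limits [V, KLO], Gaussian fluctuations [Se], quantitative homogenization [GGM, FGW], relaxation rates [GY] and quadratic fluctuations [GZ]. We are not aware of an earlier derivation of (1.1) with $\Lambda\ne0$ from a particle system whose symmetric dynamics is non-gradient at leading order.

The aim of this paper is to give such a derivation. The proof has three parts.

1. Modulo spatial gradients, the symmetric semigroup makes a local function decay like $t^{-3/2+o(1)}$ if its equilibrium averages vanish. The rate is $t^{-9/4+o(1)}$ if the function is odd under reflection.
2. These rates let us solve the stationarity equation to third order in the asymmetry.
3. The remaining error can be cancelled by changing the jump rates at a vanishing cost in path entropy. The new chain is exactly stationary, so energy methods apply to it.

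Several ideas are borrowed. The first part adapts the compactness method of Avellaneda and Lin [AL]. It uses Varadhan's theorem on closed forms [V, KL] and a cut-off estimate of the type in [JLQY], both of which we reprove in the form needed. Correcting a reference measure by local functions goes back to [EMY, FUY]. Lemma 4.5 is in the spirit of the graded sector condition [SVY]. The entropy cost in the third part is the one familiar from large deviations of empirical flows [BFG]. Section 5 adapts the multiscale argument of [GJ] and the exchange argument of [GJSi].

### Organization of the Paper

Section 2 contains the model and the results. Section 3 proves the decay estimate, and Section 4 constructs the correctors and the measure. Section 5 proves a second-order Boltzmann–Gibbs principle for this measure, from which Section 6 deduces the first theorem. Sections 7–9 treat the martingale decomposition, tightness and the limit points.

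### Notation

Let $\mathbb T=\mathbb R/\mathbb Z$, $\mathbb T_n=\mathbb Z/n\mathbb Z$, $B_R=\{x\in\mathbb Z:-R<x\le R\}$ and $\epsilon=n^{-1/2}$. Shifts are denoted by $\tau_x$, so that $\tau_x\eta_0=\eta_x$. Constants $C$ may change from line to line. We omit integer parts in box sizes.

## 2. Model and Result

Fix $\kappa\in\mathbb N$ and positive weights $\mathsf p(0),\dots,\mathsf p(\kappa)$. A configuration $\eta$ on $\mathbb Z$ or $\mathbb T_n$ takes values in $\{0,\dots,\kappa\}$. For $\rho\in(0,\kappa)$, let $\nu_\rho$ be the product measure of density $\rho$ with marginal proportional to $z^k\mathsf p(k)$ for a suitable $z>0$. Set
$$\bar\eta_x=\eta_x-\rho,\qquad \chi(\rho)=\mathrm{Var}_{\nu_\rho}(\eta_0),\qquad \Phi_f(\rho)=E_{\nu_\rho}[f].$$

Let $\eta^{x,y}$ be the result of moving a particle from $x$ to $y$. Put $\check\eta_x=\eta_{1-x}$ and $\check f(\eta)=f(\check\eta)$. A function is *even* or *odd* if $\check f=f$ or $\check f=-f$.

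An *edge function* $\phi$ is a function on $\{\eta_0>0,\eta_1<\kappa\}$, extended by zero. We regard it as attached to the transition $\eta\to\eta^{0,1}$. Put $\phi^\leftarrow(\eta)=\phi(\eta^{1,0})$, with value zero if this jump is impossible. An edge function is *even* or *odd* if $\phi^\leftarrow=\check\phi$ or $\phi^\leftarrow=-\check\phi$.

**Assumption 2.1.** The edge functions $r$ and $\alpha$ are local, and $\alpha$ is even. On $\{\eta_0>0,\eta_1<\kappa\}$ we have $r>0$ and
$$\mathsf p(\eta_0)\mathsf p(\eta_1)r(\eta)=\mathsf p(\eta_0-1)\mathsf p(\eta_1+1)\check r(\eta^{0,1}).$$

For large $n$, we consider the process on $\mathbb T_n$ with generator
$$\mathcal L_nf=\frac{n^2}2\sum_x\Big\{\tau_x[r(1+\epsilon\alpha)]\,\big(f(\eta^{x,x+1})-f(\eta)\big)+\tau_x[\check r(1-\epsilon\check\alpha)]\,\big(f(\eta^{x+1,x})-f(\eta)\big)\Big\}.$$
Its law with initial distribution $\pi$ is denoted by $\mathbb P_\pi$.

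**Example 2.2.** The PEPs of [GHS] have $r=c(\eta_0)d(\kappa-\eta_1)$, $\mathsf p(k)=1/(c!(k)\,d!(\kappa-k))$ and constant $\alpha$. With the normalization $c(\kappa)=d(\kappa)$, their gradient condition reads $d(\kappa-k)=c(\kappa)-c(k)$. Assumption 2.1 holds for all $c,d$ vanishing only at $0$. It includes the $\kappa$-exclusion process $c(k)=d(k)=\mathbf 1_{k>0}$, which is non-gradient for $\kappa\ge2$.

### 2.1. Main Result 1: Almost Invariant Measures

**Theorem 2.3.** *Fix $\rho\in(0,\kappa)$. There exist $\theta>0$ and translation invariant probability measures $\mu_n=F_n\nu_\rho$ with the following properties.*

1. *$\sup_nE_{\nu_\rho}[F_n^p]<\infty$ for every $p\in\mathbb R$.*
2. *There is a stationary Markov chain with invariant measure $\mu_n$, and with the same transitions as $\mathcal L_n$, whose law $\tilde{\mathbb P}_n$ on $[0,T]$ has relative entropy $H(\tilde{\mathbb P}_n\,|\,\mathbb P_{\mu_n})\le CTn^{-\theta}$.*

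### 2.2. Main Result 2: Scaling Limits for Density Fields

Let $\nabla_xf(\eta)=f(\eta^{x,x+1})-f(\eta)$ if the jump is possible, and $0$ otherwise. Set
$$\operatorname{grad}g=\sum_{x\in\mathbb Z}\nabla_0\tau_xg=\sum_{x\in\mathbb Z}\tau_{-x}\nabla_xg.$$
Let $\hat\xi$ be the orthogonal projection of $1$, in $L^2(r\,d\nu_\rho)$, onto the closure of $\{\operatorname{grad}g:g\text{ local}\}$. Define
$$\sigma(\rho)=E_{\nu_\rho}[r(1-\hat\xi)]=\inf_gE_{\nu_\rho}[r(1-\operatorname{grad}g)^2],\qquad \mathfrak j(\rho)=E_{\nu_\rho}[r\alpha(1-\hat\xi)].$$
For constant $\alpha$ we have $\mathfrak j=\alpha\sigma$. We will show that $\sigma>0$ and $\sigma,\mathfrak j\in C^5(0,\kappa)$. Put
$$D=\frac{\sigma(\rho)}{2\chi(\rho)},\qquad \Lambda=\frac12\mathfrak j''(\rho),\qquad v_n=n^{3/2}\mathfrak j'(\rho),\tag{2.1}$$
and define the fluctuation field
$$\mathcal X^n_t(\varphi)=\frac1{\sqrt n}\sum_{x\in\mathbb T_n}\bar\eta_x(t)\,\varphi\Big(\frac{x-v_nt}n\Big),\qquad\varphi\in C^\infty(\mathbb T).$$

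To describe the limit, let $\iota^x_\delta=\delta^{-1}\mathbf 1_{[x,x+\delta)}$ and
$$\mathcal A^\delta_t(\varphi)=\int_0^t\int_{\mathbb T}u_s(\iota_\delta^x)^2\varphi'(x)\,dx\,ds.$$

**Definition 2.4.** A continuous $\mathcal S'(\mathbb T)$-valued process $u$ is a *stationary energy solution* of (1.1) if the following hold for every $\varphi$.

1. Each $u_t$ is a white noise of variance $\chi$.
2. The $L^2$-limit $\mathcal A_t(\varphi)=\lim_{\delta\to0}\mathcal A_t^\delta(\varphi)$ exists, is continuous, and has zero quadratic variation.
3. $u_t(\varphi)-u_0(\varphi)-D\int_0^tu_s(\varphi'')ds-\Lambda\mathcal A_t(\varphi)$ is a martingale with quadratic variation $2\chi Dt\|\varphi'\|_{L^2}^2$.
4. For each $T$, the process $u_{T-t}$ satisfies item 3 with $-\Lambda$ in place of $\Lambda$.

We use the uniqueness theorem of Gubinelli and Perkowski [GP, Theorem 2.4; Section 2.3 for $\mathbb T$]. It states that such a process coincides almost surely with the Cole–Hopf solution built from $u_0$ and the driving noise. For $\Lambda=0$ this means the Ornstein–Uhlenbeck process. The conserved mode $u_0(1)$ can be removed by a Galilean shift.

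**Theorem 2.5.** *Fix $\rho\in(0,\kappa)$ and $T>0$, and let Assumption 2.1 hold. Under $\mathbb P_{\nu_\rho}$, the fields $\mathcal X^n$ converge in distribution in $D([0,T],\mathcal S'(\mathbb T))$ to the stationary energy solution of (1.1) with coefficients (2.1).*

*More generally, suppose that the initial laws $\pi_n$ have uniformly integrable densities with respect to $\nu_\rho$, and that $\mathcal X_0^n$ converges in distribution. Then $\mathcal X^n$ converges to the Cole–Hopf solution of (1.1) with the limiting initial law and independent noise.*

Bounded relative entropy $H(\pi_n|\nu_\rho)$ is enough for the uniform integrability.

### 2.3. Relationship to Earlier Results

Under the gradient condition $\hat\xi=0$. Then $\sigma=\Phi_r$, and for constant $\alpha$ the coefficients (2.1) are those of [GHS].

For $\kappa=1$ and $r=\eta_0(1-\eta_1)$, we obtain the model of [Y] at the critical speed $n^{3/2}$, for reflection-symmetric drifts that do not depend on the two exchanged sites. Theorem 2.5 identifies the predicted change of $\Lambda$ for these drifts.

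We work on the ring, whereas [GHS] works on $\mathbb Z$. The non-gradient problem on $\mathbb Z$ is not settled here. Nor do we treat the deterministic initial data and general drifts that [Y] allows at speed $n$.

## 3. Decay of the Symmetric Semigroup modulo Gradients

In this section we work on $\mathbb Z$. The symbols $E$ and $\|\cdot\|_p$ refer to $\nu=\nu_\rho$. Constants are uniform for $\rho$ in compact subsets of $(0,\kappa)$.

### 3.1. Preliminaries

For an edge function $\phi$, put
$$\mathsf d\phi=r\phi-\check r\phi^\leftarrow,\qquad\mathsf m\phi=r\phi+\check r\phi^\leftarrow.$$
Let $r_x,\mathsf d_x,\mathsf m_x$ be the translates to the bond $(x,x+1)$. Detailed balance gives
$$E[f\,\mathsf d\phi]=-E[r\phi\nabla_0f],\qquad E[\mathsf m\phi]=2E[r\phi].\tag{3.1}$$
The operator $\mathsf m$ preserves parity, while $\mathsf d$ and $\operatorname{grad}$ reverse it.

The symmetric generator is $S=\frac12\sum_x\mathsf d_x\nabla_x$, with semigroup $P_t$. Let $\mathcal D_I(f)=\sum_{x,x+1\in I}E[r_x(\nabla_xf)^2]$, and let $\mathcal D(f)=-2E[fSf]$ be the sum over all bonds. We use three conditional expectations:

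- $E_R$ conditions on the sites of $B_R$;
- $E^I$ integrates out the sites of $I$;
- $\Pi_I$ conditions on the number of particles in $I$ and on the configuration outside $I$.

Put $\mathcal N(f)=\sum_x\|f-E^{\{x\}}f\|_2^2$. For an interval $I$, and for the exchange $s_{x,y}$ of two sites,
$$\|f-\Pi_If\|_2^2\le C|I|^2\mathcal D_I(f),\qquad\|f-f\circ s_{x,y}\|_2^2\le C|y-x|\mathcal D_{[x,y]}(f).\tag{3.2}$$
The first bound is the spectral gap estimate of [GHS, Section 4.1], which also follows from [Ya]. It applies to our rates because they are bounded above and below. The second is the usual path argument.

Let $\mathscr Q$ be the algebra of functions that $B_R$-measurable functions approximate uniformly with error $O(R^{-k})$ for every $k$. It is preserved by $S$ and, by [L, Theorem I.3.9], by $P_t$. For $f\in\mathscr Q$ the function $\Phi_f$ is smooth.

We write $f\equiv g$ if $f-g=h-\tau_1h$ for some $h\in\mathscr Q$. For example, $\mathsf d\operatorname{grad}g\equiv2Sg$. For $k\ge2$, set
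$$\|f\|_{k,L}=\|f\|_k+\sup_{R\ge1}(R/L)^k\|f-E_Rf\|_k.$$
Differentiating the product measure gives
$$|\Phi_f^{(i)}(\rho)|\le C_iL^{i/2}\|f\|_2\quad\text{for $B_L$-measurable }f.\tag{3.3}$$
By dyadic summation, (3.3) holds for all $f\in\mathscr Q$ with $\|f\|_{k,L}$ on the right, provided $k>i/2$.

For $i\le5$, let $Q_{i,L}$ be the average of $\prod_{x\in A}\bar\eta_x$ over the $i$-element sets $A\subset B_{L\vee3}$. It is even, $\Phi_{Q_{i,L}}(\rho')=(\rho'-\rho)^i$, and $\|Q_{i,L}\|_p\le C_pL^{-i/2}$.

We use the Kipnis–Varadhan inequality [CLO, Lemma 4.3] in the following form. Consider a stationary process with marginal $\pi$ and generator $\mathcal L$. Suppose that, for all $f$ and $s$,
$$|E_\pi[fZ_s]|\le A\,E_\pi[-f\mathcal Lf]^{1/2}+A'\|f\|_{L^2(\pi)}.$$
Splitting $Z_s$ into an $H^{-1}$ part and an $L^2$ part gives
$$\mathbb E\sup_{t'\le t}\Big|\int_0^{t'}Z_s(\eta(s))\,ds\Big|^2\le C(A^2t+A'^2t^2).\tag{3.4}$$

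**Lemma 3.1.**

1. *For $t\le L^2$ and $k\ge2$, we have $\|(1-E_{2R})P_tE_Rf\|_k\le Ce^{-2R/(kL)}\|f\|_k$. Hence $\|P_tf\|_{k,L}\le C_k\|f\|_{k,L}$.*
2. *$\mathcal N(E_Rf)\le C\|f\|_2^2+CR^2\mathcal D_{B_{3R}}(f)$.*
3. *If $f=h-\tau_1h$ with $h\in\mathscr Q$, then $\|h-E_Rh\|_p\le4\sum_{i\ge R}\|f-E_if\|_p$ for $R\ge0$.*

*Proof.* (1) Let $\Omega=\sum_{i\ge0}c_i(E_i-E_{i-1})$, where $E_{-1}=0$ and $c_i=\exp(2[(i-R)_+\wedge R]/L)$. The bounded nonnegative operator $H_x=-\frac12\mathsf d_x\nabla_x$ commutes with $E_i$, except for $i$ in an interval $[a_x,b_x)$ of bounded length. In particular it commutes with $\Delta_x=E_{b_x}-E_{a_x-1}$.

Freezing the weights on $[a_x,b_x]$ turns $\Omega$ into an operator commuting with $H_x$. The change acts on the range of $\Delta_x$ and has norm at most $Cc_{a_x}/L$. Thus
$$E[H_xf\,\Omega f]\ge c_{a_x}\Big(\|H_x^{1/2}\Delta_xf\|_2^2-\frac CL\|H_x^{1/2}\Delta_xf\|_2\|\Delta_xf\|_2\Big)\ge-\frac{Cc_{a_x}}{L^2}\|\Delta_xf\|_2^2.$$
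Sum over $x$ and apply Gronwall's lemma to $E[P_tf\,\Omega P_tf]$. This proves the case $k=2$. Interpolation with $L^\infty$ gives the others.

(2) For $x\in B_R$, put $y=x+2R$. The norm of $(1-E^{\{x\}})E_R(f\circ s_{x,y})$ is at most that of $E[f|\eta_z,z\le y]-E[f|\eta_z,z<y]$. These martingale differences are orthogonal. The contribution of $f-f\circ s_{x,y}$ is bounded by (3.2).

(3) Write $h=\sum_{0\le i<M}\tau_if+\tau_Mh$, apply $1-E^{(-\infty,-R]}$, and let $M\to\infty$. This bounds $\|h-E^{(-\infty,-R]}h\|_p$ by half of the right-hand side. The other half-line is treated with negative shifts. ∎

### 3.2. The Gaussian Approximation

The next lemma is Varadhan's fluctuation–dissipation relation.

**Lemma 3.2.** *We have $\sigma>0$. For every $\delta>0$, there are a local function $g$ and finitely many local edge functions $\psi_x$, on the bonds $(x,x+1)$, such that*
$$\tfrac12\mathsf d1-Sg-D(\eta_0-\eta_1)=\sum_x\mathsf d_x\psi_x,\qquad\Big\|\sum_x\tau_{-x}\psi_x\Big\|_2+\|\operatorname{grad}g-\hat\xi\|_2\le\delta.$$

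*Proof.* Let $\mathcal Z\subset L^2(r\,d\nu)$ consist of the finite sums $\sum\tau_{-x}z_x$ with $z_x$ local and $\sum\mathsf d_xz_x=0$. We claim that every $\zeta\perp\mathcal Z$ is a constant plus a limit of gradients.

Test $\zeta$ against flows along cycles in the graph of configurations of $B_{2N}$. We obtain a $B_{2N}$-measurable $H$ with $\nabla_xH=E_{2N}\tau_x\zeta$ for $|x|<2N$. By (3.2) we may assume $\|H\|_2^2\le CN^3$.

Put $g_N=(3N^2)^{-1}\sum_{N<R\le2N}E_RH$. The contribution of the interior bonds of the boxes $B_R$ to $\operatorname{grad}g_N$ converges to $\zeta$. The right boundary bonds contribute $\mathbf 1_{\eta_1<\kappa}\beta_N$, where
$$\beta_N=\frac{\mathbf 1_{\eta_0>0}}{3N^2}\sum_{N<R\le2N}\big[(\tau_{-R}E_RH)(\eta-\mathbf 1_{\{0\}})-(\tau_{-R}E_RH)(\eta)\big].$$
Here $E_RH$ may be replaced by $(E_R-E_{R-1})H$. Orthogonality then gives $\|\beta_N\|_2\le CN^{-3/2}\|H\|_2\le C$.

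A fixed rearrangement of particles on finitely many nonpositive sites changes each $\tau_{-R}E_RH$ by $O(1)$ in $L^2$. If site $0$ stays occupied, it therefore changes $\beta_N$ by $O(1/N)$. By the Hewitt–Savage law, any weak limit of $\beta_N$ depends only on $\eta_0$. Exchanging sites $0$ and $-1$ shows that it is constant on $\{\eta_0>0\}$. The left boundary is symmetric, and the claim follows.

Choose a local edge function $\beta$ with $\mathsf d\beta=\eta_0-\eta_1$. This is possible because $\Pi_{\{0,1\}}(\eta_0-\eta_1)=0$. By (3.1), $E[r\beta]=\chi$ and $\beta$ is orthogonal to gradients. Hence $\chi^2=E[r\beta(1-\hat\xi)]^2\le E[r\beta^2]\,\sigma$.

Moreover, $\frac12(1-\hat\xi)-D\beta$ is orthogonal to constants and to gradients, so it lies in $\overline{\mathcal Z}$. Approximate it by $\sum\tau_{-x}z_x$, approximate $\hat\xi$ by $\operatorname{grad}g$, and take $\psi_x=\mathbf 1_{x=0}(\frac12-D\beta)-\frac12\nabla_xg-z_x$. ∎

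In the next two lemmas, $L_j\to\infty$ and $\rho_j\to\rho$, and quantities with index $j$ refer to $\nu_{\rho_j}$. Put $X_j(\varphi)=L_j^{-1/2}\sum_x\varphi(x/L_j)(\eta_x-\rho_j)$. A *polynomial* $\Psi(X_j)$ is a polynomial in finitely many $X_j(\varphi)$, where each $\varphi$ is a Schwartz function times the indicator of an interval.

Let $\omega$ be a white noise of variance $\chi$ on $\mathbb R$. Let $\bar P_t$ be the Ornstein–Uhlenbeck semigroup, which acts on each Wiener chaos kernel as $e^{tD\Delta}$.

**Lemma 3.3.** *For a Schwartz function $\varphi$ and $\Psi(\omega)=e^{\mathrm i\omega(\varphi)}$, we have $\|P_{tL_j^2}\Psi(X_j)-(\bar P_t\Psi)(X_j)\|_2\to0$.*

*Proof.* Write $L=L_j$, $\varphi_s=e^{(t-s)D\Delta}\varphi$ and $a_x=\varphi_s(\frac{x+1}L)-\varphi_s(\frac xL)$. Take $g,\psi$ from Lemma 3.2 at density $\rho$. Its identity is pointwise, and the norms of its local functions are continuous in the density. For $Y_s=X_j(\varphi_s)-L^{-1/2}\sum a_x\tau_xg$, summation by parts gives
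$$(\partial_s+L^2S)Y_s=L^{3/2}\sum_xa_x\tau_x\sum_y\mathsf d_y\psi_y+o(1)\quad\text{in }L^2.$$
By (3.1) and (3.4), the time integral of this expression is $O(\delta)+o(1)$ in $L^2$.

The martingale of $Y$ has vanishing jumps, and its bracket converges to $E[r(1-\operatorname{grad}g)^2]\int_0^t\|\varphi_s'\|_{L^2}^2ds$. Apply the martingale central limit theorem conditionally on $\eta(0)$, and let $\delta\to0$. We obtain
$$P_{tL^2}\Psi(X_j)=\exp\Big(\mathrm iX_j(\varphi_0)-\frac\sigma2\int_0^t\|\varphi_s'\|_{L^2}^2ds\Big)+o(1).$$
Since $\sigma=2\chi D$, this is Mehler's formula. ∎

**Lemma 3.4.** *Suppose $\|f_j\|_{2,L_j}+L_j\mathcal D(f_j)^{1/2}\le C$. Along a subsequence, for each $\delta>0$ there is a polynomial $\Psi$ with $\limsup_j\|f_j-\Psi(X_j)\|_2\le\delta$.*

*Proof.* Choose $R$ so large that $f_j$ is close to $E_{RL_j}f_j$. Divide $B_{RL_j}$ into blocks of length $\delta'L_j$, and let $\Pi$ condition on their particle numbers. By the tensorized form of (3.2), applying $\Pi$ costs at most $C\delta'$.

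The form $\mathcal N$ counts the degree in the Hoeffding decomposition. By Lemma 3.1(2), $E_{RL_j}f_j$ is therefore close to its part of degree at most $M$, for some $M$ independent of $j$. Symmetrize this part within each block, which does not change its image under $\Pi$.

The result is a polynomial of degree at most $M$ in the centered, normalized counts of the values $1,\dots,\kappa$ in each block. These counts have a nondegenerate Gaussian limit, so the coefficients are bounded. Pass to a subsequence along which they converge. By the multinomial local limit theorem, the image under $\Pi$ is asymptotic to a fixed polynomial in the normalized block sums. Bounded fourth moments make this an $L^2$ approximation. A diagonal argument in $\delta$ finishes the proof. ∎

### 3.3. The Decay Estimate

We call $V\in\mathscr Q$ *admissible with exponent $b$* in either of two cases:

- $b=3$, and $\Phi_V^{(i)}(\rho)=0$ for $0\le i\le5$;
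- $b=9/2$, and $V$ is odd.

**Proposition 3.5.** *Let $V$ be admissible, let $a<b$, and let $k\ge k_0(a)$. For $1\le L_0\le L$ there is $V_L\equiv P_{L^2}V$ such that*
$$\|V_L\|_{k,L}\le C_{a,k}(L_0/L)^a\|V\|_{k,L_0}.$$
*If $V$ is even or odd, so is $V_L$.*

We first treat one step.

**Lemma 3.6.** *For $p\ge2$ there is $C_p$ with the following property. For each $K\ge1$, all sufficiently large $L$, and every admissible $B_L$-measurable $V$, there is a $B_{2L}$-measurable $\tilde V\equiv V$ with*
$$\|\tilde V\|_p\le C_p\|V\|_p,\qquad\|P_{K^2L^2}\tilde V\|_p\le C_pK^{-b}\|V\|_p.$$

*Proof.* Arguing by contradiction, it suffices to prove the bounds along a subsequence of any sequence $(L_j,\rho_j,V_j)$ with $L_j\to\infty$ and $\|V_j\|_p=1$. We may assume that $\rho_j\to\rho$ and that $E[V_j\Psi(X_j)]\to E[V\Psi(\omega)]$ for all polynomials, where $\|V\|_2\le1$. The chaos kernels $v_i$ of $V$ are supported in $[-1,1]^i$, and $v_0=0$.

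*Step 1: subtracting a gradient.* For $1\le i<2b$, let $T_i(k)$ be the sum of the terms of degree less than $b-i/2$ in the Taylor series of the Fourier transform $\hat v_i$ at zero. We claim that the symmetric polynomial $T_i$ is divisible by $k_1+\dots+k_i$.

If $b=3$, then $V_j$ is orthogonal to polynomials of degree at most five in the particle number of $B_{L_j}$. Thus $T_i(0)=0$. This settles $i=1$, and for $i\ge2$ the degree of $T_i$ is at most one.

If $b=9/2$, then $T_i$ is odd. This settles $i=1$. For $i=2$ we have $T_2(k,-k)=T_2(-k,k)=-T_2(k,-k)$. For $i\ge3$ the degree is less than three, so $T_i$ is linear. This proves the claim.

We can therefore choose symmetric kernels $h_i$, depending linearly on $T_i$, such that $\tilde v_i=v_i+(\partial_1+\dots+\partial_i)h_i$ satisfies
$$|\hat{\tilde v}_i(k)|\le C|k|^{b-i/2}.$$
We take $h_i$ in a fixed finite-dimensional space spanned by tensor products of functions in $C_c^\infty(-1,1)$. For $i\ge2b$, put $\tilde v_i=v_i$.

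Let $\Psi$ be the polynomial with chaos kernels $h_i$, and set $\tilde V_j=V_j+L_j(1-\tau_1)\Psi(X_j)$. These functions are bounded in $L^p$. They converge, in the weak sense above, to the variable $\tilde V$ with kernels $\tilde v_i$.

*Step 2: the Gaussian estimate.* For $i<2b$, Plancherel's identity gives $\|e^{K^2D\Delta}\tilde v_i\|_{L^2}\le CK^{-b}$. Also, $e^{K^2D\Delta}$ maps $L^2[-1,1]$ to $L^2(\mathbb R)$ with norm at most $CK^{-1/2}$. By Gaussian hypercontractivity, for $K$ large depending on $p$,
$$\|\bar P_{K^2}\tilde V\|_p\le C_pK^{-b}+\sum_{i\ge2b}(C_pK^{-1/2})^i\le C_pK^{-b}.$$
For bounded $K$, the lemma follows from contractivity.

*Step 3: passage to the limit.* Let $\mathsf T_j=P_{K^2L_j^2}E_{2L_j}$. By Lemma 3.1(1) and the spectral theorem, Lemma 3.4 applies to the image under $\mathsf T_j$ of any $L^2$-bounded sequence. By self-adjointness and Lemma 3.3, the weak limit of $\mathsf T_j\tilde V_j$ is $\bar P_{K^2}\tilde V$. The approximating polynomials of Lemma 3.4 are then within $\delta$ of this limit. Hence $\mathsf T_j\tilde V_j$ converges to it in distribution.

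Lemma 3.4 also shows that $\|\mathbf 1_{A_j}\mathsf T_j\|_{2\to2}\to0$ whenever $\nu_{\rho_j}(A_j)\to0$. Interpolation with $L^\infty$ gives $\|\mathbf 1_{A_j}\mathsf T_j\|_{p\to p}\to0$. Thus $|\mathsf T_j\tilde V_j|^p$ is uniformly integrable, and the $L^p$ norms converge. ∎

*Proof of Proposition 3.5.* Choose $\delta\in(0,1/4)$ with $(1-2\delta)b>a$, and let $k\ge b/\delta$. Suppose $\|V\|_{k,M}\le1$. Put $M'=K^\delta M$ and
$$V^0=E_{M'}V-\sum_{i\le5}\frac{\Phi^{(i)}_{E_{M'}V}(\rho)}{i!}Q_{i,M'}.$$
The sum vanishes if $V$ is odd. The function $V^0$ is admissible, and (3.3) gives $\|V-V^0\|_{k,M'}\le CK^{-\delta k}$.

For large $M$, apply Lemma 3.6 to $V^0$ with ratio $K^{1-2\delta}$. With $t=(K^{1-\delta}M)^2$, the function $V'=P_t(\tilde V^0+V-V^0)\equiv P_tV$ satisfies
$$\|V'\|_k\le CK^{-(1-2\delta)b},\qquad\|V'\|_{k,\sqrt t}\le C.$$
The second bound comes from Lemma 3.1(1). It shows that the supremum in $\|V'\|_{k,KM}$ is at most $CK^{-\delta k}$. Since $C$ is independent of $K$, we can fix $K$ so that $\|V'\|_{k,KM}\le K^{-a}$.

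If $V$ has a parity, replace $V'$ by its part of that parity. Then $V'$ is admissible and we can iterate. The total time used before reaching scale $L$ is at most $L^2$. Lemma 3.1(1) covers the remaining time and the bounded initial scales. ∎

## 4. Correctors

### 4.1. Conventions

We write $A\prec A'$ if $A\le C_\delta n^\delta A'$ for every $\delta>0$, uniformly in the other indices. We write $f=O_\prec(v)$ if $\|f\|_p\prec v$ for every $p<\infty$. Additive errors that are $O(n^{-k})$ for all $k$ are suppressed.

A function is *tempered* if it is $O_\prec(n^C)$ for some $C$. It is *negligible* if $\|f\|_{k,1}=O(n^{-k})$ for every $k$. It has *scale $L$* if it is a negligible function plus a tempered $B_R$-measurable function with $R\prec L$. We place a function of scale $L\le\sqrt n$ on the ring by discarding its negligible part.

Scale $L$ is preserved by products, $\mathsf d$, $\mathsf m$, $\operatorname{grad}$ and $S$, and by $P_t$ for $t\le CL^2$. For $f$ of scale $L$, we have:

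- **(R1)** If $f'=O_\prec(v)$, then $\|f'f\|_2\prec v\|f\|_2$.
- **(R2)** $\|\sum_xa_x\tau_x(f-Ef)\|_p\prec(L\sum_xa_x^2)^{1/2}\|f\|_p$ for $p\ge2$.
- **(R3)** $\|\operatorname{grad}f\|_2^2\prec L\|f\|_2\|Sf\|_2$ and $\|\operatorname{grad}f\|_p\prec L\|f\|_p$.
- **(R4)** If $f=h-\tau_1h$ and $Eh=0$, then $h$ has scale $L$ and $\|h\|_p\prec L\|f\|_p$.

For (R1), split according to whether $|f'|\le n^\delta v$. For (R2), split the sum into sums of independent terms. Rule (R3) follows from the triangle and Cauchy–Schwarz inequalities, and (R4) is Lemma 3.1(3).

Define the seminorm
$$[f]=\sup\Big\{\Big\|\sum_xa_x\tau_x(f-Ef)\Big\|_2:\sum_xa_x^2\le1\Big\}.$$
By (R2), $[f]\prec L^{1/2}\|f\|_2$. In this section, scales are powers of two.

**Corollary 4.1.** *Let $V=O_\prec(v)$ be admissible of scale $L_0$, with $n^{-C}\le v\le n^C$. Put $v_L=v(L_0/L)^b$. For $L_0\le L\le n$ there are centered functions $g_L,V_L$ of scale $L$ with*
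$$g_L=O_\prec(L^2v_L),\qquad Sg_L,\ V_L=O_\prec(v_L),\qquad V-S\sum_{L_0\le M\le L}g_M\equiv V_L.$$
*They inherit any parity of $V$, and $\sum_{M\le L}g_M\equiv-\int_0^{L^2}P_tV\,dt$.*

*Proof.* For some $R\prec L_0$ we have $\|V\|_{k,R}\prec v$ for every $k$. If $L\le R$, take $V_L=P_{L^2}V$. Otherwise apply Proposition 3.5 from scale $R$, letting $a\uparrow b$ and $k\to\infty$ sufficiently slowly with $n$. Then $V_L=O_\prec(v_L)$, and $V_L-E_{R'}V_L$ is negligible for $R'=n^{1/\sqrt k}L$. Finally put $g_{L_0}=-\int_0^{L_0^2}P_tV\,dt$ and $g_{2L}=-\int_0^{3L^2}P_tV_L\,dt$. ∎

We fix two scales
$$\lambda\asymp n^{1/1000},\qquad\ell\asymp n^{1/3}\lambda^{1/2}.$$

### 4.2. First Order

Apply Corollary 4.1 to the odd function $\frac12\mathsf d\alpha$. From now on $g_L$ and $V_L$ denote the resulting odd functions. We choose each $V_L$ with $n=L$, so that they do not depend on $n$. Put
$$g^L=\sum_{M\le L}g_M,\qquad\xi_L=\operatorname{grad}g_L,\qquad\xi^L=\operatorname{grad}g^L,\qquad\xi^{1/2}=0.$$
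Then $\mathsf d(\alpha-\xi^L)\equiv2V_L$, and
$$g_L=O_\prec(L^{-5/2}),\quad Sg_L,V_L=O_\prec(L^{-9/2}),\quad\|\xi_L\|_2\prec L^{-3},\quad\xi_L=O_\prec(L^{-3/2}).\tag{4.1}$$
Hats denote the same objects with $\alpha$ replaced by $1$.

**Lemma 4.2.** *We have $\hat\xi^L\to\hat\xi$ in $L^2$, and $\sigma,\mathfrak j\in C^5(0,\kappa)$. As functions of the density, the means of*
$$r(1-\hat\xi^L),\qquad r\alpha(1-\hat\xi^L),\qquad r\xi^L(1-\hat\xi^L),\qquad r\xi^L(\alpha-\xi^L)$$
*converge to $\sigma,\mathfrak j,0,0$. For $i\le5$, the errors in the $i$-th derivatives are $O(L^{i/2-3+\delta})$ for every $\delta>0$, locally uniformly.*

*Proof.* Since $\operatorname{grad}$ vanishes on functions $h-\tau_1h$, neither $\xi^L$ nor $\hat\xi^L$ depends on $\rho$. By (4.1), $\xi^L$ converges in $L^2$. For local $f$,
$$E[r(\alpha-\xi^L)\operatorname{grad}f]=-2\sum_xE[V_L\tau_xf]\to0.$$
So the limit is the projection of $\alpha$ onto the closure of the gradients. The same holds for $\hat\xi^L$, which identifies the four limits.

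The dyadic increments of the four functions have scale $L$ and $L^2$ norm $O(L^{-3+\delta})$, locally uniformly in $\rho$. Apply (3.3) and sum. ∎

### 4.3. Second Order

Put $H^L=\mathsf m[\xi^L(\alpha-\xi^L)]$.

**Lemma 4.3.** *For $L\le\ell$ there are centered even functions $g^{(2)}_L$ of scale $L$ such that*
$$g_L^{(2)}=O_\prec(L^{-1}),\qquad\|Sg_L^{(2)}\|_2\prec L^{-3}.$$
*Their sum $g^{(2)}$ satisfies $Sg^{(2)}\equiv H^\ell+O_\prec(\ell^{-3})$, with an error of scale $\ell$.*

*Proof.* With $\beta_L=\alpha-\xi^L-\xi^{L/2}=O_\prec(1)$, we have
$$H^L-H^{L/2}=\mathsf m[\beta_L\xi_L]\equiv U_L:=\sum_x\mathsf m_x[\tau_x\beta_L\,\nabla_xg_L].$$
By (R1), $\|U_L\|_2\prec L^{1/2}\mathcal D(g_L)^{1/2}\prec L^{-3}$.

We obtain the same bound in $L^p$ after averaging in time. Let
$$\Gamma=\sum_x\mathsf m_x[(\nabla_xg_L)^2]=2S(g_L^2)-4g_LSg_L.$$
By (4.1), $\int_0^{L^2}P_t\Gamma\,dt=O_\prec(L^{-5})$. Up to a negligible error, $U_L^2\le\Gamma\,\Gamma'$, where $\Gamma'=\sum_{|x|\le R}\tau_x\mathsf m[\beta_L^2]=O_\prec(L)$ for some $R\prec L$. Cauchy–Schwarz gives
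$$\int_0^{L^2}P_t|U_L|\,dt=O_\prec(L^{-1}).\tag{4.2}$$

By Lemma 4.2, $\mathsf Q^L=\sum_{i\le5}\Phi_{H^L}^{(i)}(\rho)Q_{i,L}/i!$ is $O_\prec(L^{-3})$. The even function $\tilde U_L=U_L-\mathsf Q^L+\mathsf Q^{L/2}$ is admissible with $b=3$ and obeys the same bounds as $U_L$. Moreover, $H^\ell\equiv\sum_{L\le\ell}\tilde U_L+\mathsf Q^\ell$ and
$$\tilde U_L=-S\int_0^{L^2}(1-t/L^2)P_t\tilde U_L\,dt+L^{-2}\int_0^{L^2}P_t\tilde U_L\,dt.$$
By (4.2), the first integral has the bounds required of $g_L^{(2)}$, and the last term is $O_\prec(L^{-3})$. Apply Corollary 4.1 to the last term up to scale $\ell$, and collect the $O(\log n)$ terms at each scale. ∎

Put $\zeta_L=\operatorname{grad}g_L^{(2)}$ and $\zeta^L=\sum_{M\le L}\zeta_M$. These edge functions are odd, and by (R3),
$$\|\zeta_L\|_2\prec L^{-3/2},\qquad\zeta_L=O_\prec(1).\tag{4.3}$$

### 4.4. Third Order

**Lemma 4.4.** *Let $U$ be odd, tempered and $B_R$-measurable, with $R\prec L$. Suppose that $|E[fU]|\le A$ for every $B_R$-measurable $f$ satisfying*
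$$\|f\|_2^2+\mathcal N(f)+R^2\mathcal D_{B_R}(f)\le R^2.\tag{4.4}$$
*Then $U\equiv\mathsf d\phi$, where $\phi$ has scale $L$ and $\|\phi\|_2\prec L^{1/2}A$. In particular, one can always obtain $\|\phi\|_2\prec L^{3/2}\|U\|_2$.*

*Proof.* Let $I=B_{3R}$. Oddness gives $\Pi_IU=0$. We can thus solve $\sum_{x,x+1\in I}\mathsf d_x\nabla_xf=U$ with $\Pi_If=0$. By (3.2), Lemma 3.1(2) and Jensen's inequality,
$$\mathcal D_I(f)=-E[(E_Rf)U]\le CA\,\mathcal D_I(f)^{1/2}.$$
Take $\phi=\sum_{x,x+1\in I}\tau_{-x}\nabla_xf$. Interpolating the spectral gap with $L^\infty$-contractivity gives $\|f\|_p\le C_pR^2\|U\|_p$, so $\phi$ is tempered. ∎

By (4.3), the general bound gives only $\|\phi\|_2\prec1$ for a term linear in $\zeta_L$. The next lemma supplies the gain we need.

**Lemma 4.5.** *For $\lambda^8\le L\le\ell$ we have $\mathsf m[(2\xi^\lambda-\alpha)\zeta_L]\equiv\mathsf d\phi$, where $\phi$ has scale $L$ and $\|\phi\|_2\prec\lambda^{-3/2}$.*

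*Proof.* Write $g=g_L^{(2)}$ and $J=\alpha-\xi^\lambda$. By Lemmas 4.3 and 3.1(2),
$$\mathcal D(g)^{1/2}\prec L^{-2},\qquad\mathcal N(g)^{1/2}\prec L^{-1}.$$
By (R4), $\mathsf dJ=2V_\lambda+h-\tau_1h$ with $Eh=0$ and $\|h\|_2\prec\lambda$.

Discard all negligible parts. Then $g$ is $B_{R_1}$-measurable, and $r,J,g^\lambda,V_\lambda,h,\tau_1h$ are $B_{\lambda'}$-measurable, where $R_1\prec L$ and $\lambda'\prec\lambda$. Sums below run over $|x|\le R_1+2\lambda'$, and $R=R_1+4\lambda'$.

The function in the statement is equivalent to the odd function $U^1-U^2$, where
$$U^1=\sum_x\mathsf m_x[\tau_x\xi^\lambda\,\nabla_xg],\qquad U^2=\sum_x\mathsf m_x[\tau_xJ\,\nabla_xg].$$
Let $f$ satisfy (4.4). With $K=\sum_x\tau_xg^\lambda=O_\prec(L)$, the product rule gives
$$U^1=\sum_x\mathsf d_x[(2K+\nabla_xK)\nabla_xg]-4KSg.$$
Hence $|E[fU^1]|\prec L\cdot L^{-2}+L\cdot L\cdot L^{-3}\prec L^{-1}$.

For $U^2$, put $I_x=x+B_{\lambda'}$ and $f^x=E^{I_x}f$. By (3.1) and summation by parts,
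$$E[fU^2]=\sum_xE\big[(f-f^x)\mathsf m_x[\tau_xJ\nabla_xg]\big]-4\sum_xE[f^xg\,\tau_xV_\lambda]-2\sum_xE[(f^x-f^{x-1})g\,\tau_xh].$$
The boundary terms vanish because $h$ is centered.

The first sum is $\prec(\lambda\mathcal N(f)\mathcal D(g))^{1/2}\prec\lambda^{1/2}L^{-1}$.

In the second sum we may replace $g$ by $g-\Pi_{I_x}g$, since $V_\lambda$ is odd. As $f^x$ and $\tau_xV_\lambda$ are independent, (3.2) shows that this sum is
$$\prec L\,\lambda^{-9/2}\,\lambda\,(L\lambda)^{1/2}L^{-2}=\lambda^{-3}L^{-1/2}.$$

For the third sum, put $I=I_x\cap I_{x-1}$, $\{y\}=I_x\setminus I$ and $\{z\}=I_{x-1}\setminus I$. Let $s$ be the operator exchanging the sites $y$ and $z$. Then
$$f^x-f^{x-1}=(1-s)E^{I_x}(f-E^{\{z\}}f)+E^{I_{x-1}}(sf-f).$$
The function $\tau_xh$ is centered and depends only on $I$. The $x$-th term is therefore at most
$$\|h\|_2\Big(\|f-E^{\{z\}}f\|_2\,\|g-sg\|_2+\|sf-f\|_2\,\|g-E^Ig\|_2\Big).$$
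By (3.2), the third sum is
$$\prec\lambda^2\mathcal N(f)^{1/2}\mathcal D(g)^{1/2}+\lambda^{5/2}\mathcal D_{B_R}(f)^{1/2}\mathcal N(g)^{1/2}\prec\lambda^{5/2}L^{-1}.$$

Lemma 4.4 now gives $\|\phi\|_2\prec\lambda^{5/2}L^{-1/2}+\lambda^{-3}\prec\lambda^{-3/2}$. ∎

Define $\Theta(\xi,\zeta)=\mathsf d[\frac43\xi^3-2\alpha\xi^2]+\mathsf m[(2\xi-\alpha)\zeta]$.

**Lemma 4.6.** *There is an odd function $g^{(3)}=O_\prec(\lambda^{16})$ of scale $\lambda^{13}$ such that $2Sg^{(3)}+\Theta(\xi^\ell,\zeta^\ell)\equiv\mathsf d\phi$, where $\phi$ has scale $\ell$ and $\|\phi\|_2\prec\lambda^{-3/2}$.*

*Proof.* We first check that $\Theta(\xi^\ell,\zeta^\ell)-\Theta(\xi^\lambda,\zeta^{\lambda^8})$ is equivalent to such a $\mathsf d\phi$. For the $\mathsf d$-part this follows from $\xi^\ell-\xi^\lambda=O_\prec(\lambda^{-3/2})$. The $\mathsf m$-part is
$$\sum_{\lambda^8<L\le\ell}\mathsf m[(2\xi^\lambda-\alpha)\zeta_L]+2\sum_{\lambda<M\le\ell}\ \sum_{L\le\ell}\mathsf m[\xi_M\zeta_L].$$
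Lemma 4.5 handles the first sum. By (4.1), (4.3) and (R1), $(M\vee L)^{3/2}\|\xi_M\zeta_L\|_2\prec M^{-3/2}$. So Lemma 4.4 handles the second.

Now apply Corollary 4.1 to the odd function $-\frac12\Theta(\xi^\lambda,\zeta^{\lambda^8})=O_\prec(1)$, from scale $\lambda^8$ to scale $\lambda^{13}$. The remainder is $O_\prec(\lambda^{-45/2})$. By Lemma 4.4, its contribution to $\|\phi\|_2$ is $\prec\lambda^{-3}$. ∎

### 4.5. The Measure $\mu_n$

Set
$$\gamma=2\epsilon g^\ell+\epsilon^2g^{(2)}+\epsilon^3g^{(3)}=O_\prec(\epsilon).$$
After a negligible modification, $\gamma$ is centered, $B_{R_0}$-measurable with $R_0\prec\ell$, and bounded by $n^{-0.49}$. In particular, $R_0\|\gamma\|_\infty\le n^{-0.15}$ for large $n$.

On the ring, put $G_I=\sum_{x\in I}\tau_x\gamma$ and $G=G_{\mathbb T_n}$. Let $\tilde G$ be $G$ truncated at $\pm(\log n)^{3/4}$, and define
$$F=e^{\tilde G}/E[e^{\tilde G}],\qquad\mu=\mu_n=F\nu.$$

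**Lemma 4.7.**

1. *For an interval $I$, we have $G_I=2\epsilon\sum_{x\in I}\tau_xg^\ell+O_\prec(\epsilon^2|I|^{1/2})=O_\prec(\epsilon|I|^{1/2})$. For an exchange $s$ of two sites, $G-G\circ s=O_\prec(\epsilon)$.*
2. *$E[e^{tG_I}]\le e^{Ct^2}$ for $|t|\le n^{1/10}$.*
3. *All moments of $F^{\pm1}$ are bounded, $\|F^{\pm1}\|_\infty\prec1$, and $\|e^G-e^{\tilde G}\|_p=O(n^{-k})$ for all $p,k$.*
4. *Under $\mu$, the field $n^{-1/2}\sum_x\varphi(x/n)\bar\eta_x$ converges, with all moments, to a white noise of variance $\chi$. Here $\varphi$ may be any bounded piecewise continuous function.*

*Proof.* Item 1 follows by applying (R2), or the triangle inequality, at each scale.

Since $g_L$ does not depend on $n$, (4.1) gives $\|g^\ell-E_Rg^\ell\|_2\le C(1+R)^{-2}$ uniformly in $n$. Together with item 1, this yields $\mathrm{Var}(G_I)\le C|I|/n$. Divide $I$ into blocks of length of order $R_0$, forming three families of independent blocks. Each block sum is centered and bounded by $n^{-1/10}$. The elementary exponential moment bound and Hölder's inequality give item 2.

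Consequently $\nu(G\ne\tilde G)\le2e^{-c(\log n)^{3/2}}$, and item 3 follows.

For item 4, use blocks of length $n^{0.9}$ separated by gaps of length $2R_0$. Lyapunov's theorem shows that, under $\nu$, every joint limit point of $G$ and the field is Gaussian. Since $g^\ell$ is odd, (3.3) gives $|\Phi_\gamma'(\rho)|\prec\epsilon^2\ell^{1/2}$. So the covariance of $G$ and the field, which is $\chi\Phi_\gamma'(\rho)n^{-1/2}\sum_x\varphi(x/n)$, tends to zero. They are thus independent in the limit, and item 3 completes the proof. ∎

Let $w=\operatorname{grad}\gamma$, so that $\nabla_xG=\tau_xw$. Detailed balance gives
$$E[e^G\mathcal L_nf]=\frac{n^2}2E\Big[e^Gf\sum_x\tau_x\mathcal E\Big],\tag{4.5}$$
where
$$\mathcal E=\mathsf d[\sinh w-\epsilon\alpha(1+\cosh w)]+\mathsf m[\cosh w-1-\epsilon\alpha\sinh w].$$

**Proposition 4.8.** *We have $n^2\mathcal E\equiv\sqrt n\,\mathsf d\phi+V$, where $\phi$ and $V$ have scale $\ell$, and*
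$$\|\phi\|_2\prec\lambda^{-3/2},\qquad\ell\,[V]\prec n^{1/2}\lambda^{-3/4}.$$

*Proof.* Insert $w=2\epsilon\xi^\ell+\epsilon^2\zeta^\ell+\epsilon^3w_3$, where $w_3=\operatorname{grad}g^{(3)}=O_\prec(\lambda^{29})$. Then
$$\mathcal E=2\epsilon\,\mathsf d(\xi^\ell-\alpha)+\epsilon^2(\mathsf d\zeta^\ell-2H^\ell)+\epsilon^3\big(\mathsf dw_3+\Theta(\xi^\ell,\zeta^\ell)\big)+\epsilon^4\mathcal E_4+O_\prec(\epsilon^5\lambda^{29}).$$
By (4.1) and Lemma 4.3, the contributions of the first two terms to $\ell[V]$ are
$$\prec n^{3/2}\ell^{-3}+n\ell^{-3/2}\prec n^{1/2}\lambda^{-3/4}.$$
The third term is covered by Lemma 4.6.

The term $\mathcal E_4$ is obtained by applying $\mathsf d$ and $\mathsf m$ to polynomials in $\alpha,\xi^\ell,\zeta^\ell,w_3$ of degree at most one in $w_3$. Telescope $\xi^L,\zeta^L$ over $\lambda^{13}\le L\le\ell$. The increments have $L^2$ norm $\prec\lambda^{29}L^{-3/2}$, so $[\mathcal E_4]\prec\lambda^{36}$. Both $\ell\lambda^{36}$ and the remainder's contribution $\ell^{3/2}\epsilon\lambda^{29}$ are $O(n^{0.4})$. ∎

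## 5. The Boltzmann–Gibbs Principle

From now on we work on the ring. Let $\mathcal D_\mu(f)=\sum_xE_\mu[r_x(\nabla_xf)^2]$ and
$$\|Z\|_*=\sup\{E_\mu[fZ]:E_\mu[f^2]+n^2\mathcal D_\mu(f)\le1\}.$$
By Lemma 4.7(3), the test functions satisfy $\|f\|_2+n\mathcal D(f)^{1/2}\prec1$. For tempered $Z$, we may also replace $e^{\tilde G}$ by $e^G$ in $E_\mu[fZ]$.

For $a\in C^1(\mathbb T)$, write $a_x=a(x/n)$ and $Z_a(V)=\sum_xa_x\tau_xV$. Define the seminorm
$$\mathfrak n(V)=\inf_{c\in\mathbb R}\ \sup_{\|a\|_{C^1}\le1}\|Z_a(V-c)\|_*.$$
Cauchy–Schwarz and summation by parts give
$$\mathfrak n(V)\prec\sqrt n\,[V],\qquad\mathfrak n(V-\tau_yV)\prec|y|n^{-1/2}[V].\tag{5.1}$$
Finally, put $q_L=(L^{-1}\sum_{x=0}^{L-1}\bar\eta_x)^2-\chi/L$ and $V^{\rm odd}=(V-\check V)/2$. Derivatives of $\Phi$ are evaluated at $\rho$.

**Proposition 5.1 (Second-order Boltzmann–Gibbs principle).** *Let $\theta>0$, and let $V$ have scale $\ell$ and satisfy $\ell[V]\prec n^{1/2-\theta}$. There are $\theta'>0$ and $c=c_n\in\mathbb R$ such that, for $L,L'\in[n^{0.9},2n^{0.9}]$,*
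$$\mathfrak n\big(V-c\bar\eta_0-\tfrac12\Phi_V''q_L\big)\prec n^{-\theta'}(1+|\Phi_V''|),\qquad\sqrt n\,|c-\Phi_V'|\prec n^{-\theta'}+n^{1/4}[V^{\rm odd}].$$
*Moreover, $\mathfrak n(q_L)\prec1$ and $\mathfrak n(q_L-q_{L'})\prec n^{-\theta'}$.*

On larger scales we need an estimate without the loss $n^\delta$.

**Proposition 5.2 (Doubling the box).** *For $n^{0.9}\le L\le n/8$ and every $f$,*
$$|E_\mu[fZ_a(q_L-q_{2L})]|\le C\Big(L\sum_xa_x^2\Big)^{1/2}\mathcal D_\mu(f)^{1/2}+Cn^{-1/10}\|a\|_\infty\|f\|_{L^2(\mu)}.$$

Proposition 5.1 follows from two lemmas. We may assume $\theta\le1/100$, and we put $K=n^{\theta/8}$. Call a tempered $B_L$-measurable function $U$ an *$L$-remainder* if $\Phi_U=\Phi_U'=\Phi_U''=0$ at $\rho$.

**Lemma 5.3 (Equivalence of ensembles).** *An $L$-remainder $U$ satisfies $\|\Pi_{B_{KL/2}}U\|_2\prec K^{-3/2}\|U\|_2$.*

*Proof.* Let $M=KL$ be the size of the box and $N$ its particle number. We may discard values $N=k$ with $|k-\rho M|>\sqrt M\log n$. For any other $k$, tilt $\nu$ by $e^{zN}$ so that $N$ has mean $k$. Then $|z|\le CM^{-1/2}\log n$. By the local limit theorem, the tilted probability of $\{N=k\}$ is at least $cM^{-1/2}$.

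Let $\bar N=\sum_{x\in B_L}\bar\eta_x$. Since $U$ is orthogonal to $1,\bar N,\bar N^2$, Taylor's formula gives
$$|E[Ue^{(z+\mathrm it)\bar N}]|\le C\|U\|_2L^{3/2}|z+\mathrm it|^3.$$
Also $E[e^{z\bar N}]\ge1$. By Fourier inversion, the tilted mean of $U\mathbf 1_{N=k}$ is bounded in absolute value by
$$C\|U\|_2L^{3/2}\int_{-\pi}^\pi|z+\mathrm it|^3e^{-cMt^2}dt\prec M^{-1/2}K^{-3/2}\|U\|_2.$$
Dividing the two bounds proves the lemma. ∎

Let $\mathfrak q=\max\{\mathfrak n(Q_{2,L}):R_0\le L\le n/10\}$.

**Lemma 5.4.** *Let $R_0\le L\le n/10$, and let $U$ be an $L$-remainder with $L^{3/2}\|U\|_2\prec n^{1/2-\theta}$. There is $c\in\mathbb R$ such that*
$$\mathfrak n(U-c\bar\eta_0)\prec n^{-\theta/2}(1+\mathfrak q),\qquad\sqrt n\,|c|\prec n^{-\theta/2}+KL\|U^{\rm odd}\|_2.$$

*Proof.* If $L>nK^{-4}$, take $c=0$. Then (5.1) gives $\mathfrak n(U)\prec n^{1-\theta}/L\le n^{-\theta/2}$.

Otherwise we reduce the assertion to the same assertion at $L'=KL$. A bounded number of such reductions suffices. Put
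$$s=(L'/n)^{1/2}\le K^{-3/2},\qquad\varrho=n^{-1/2}L'^{3/2}\|U\|_2\prec K^{3/2}n^{-\theta}.$$
Let $B=B_{L'/2}$ and $\Pi=\Pi_B$. Let $I$ be the symmetric interval of those $x$ for which $x+B_{R_0}$ meets $B$. The $B_{L'}$-measurable function
$$\tilde U=\Pi(Ue^{G_I})/\Pi(e^{G_I})$$
is the conditional expectation corresponding to $\Pi$ under $e^G\nu$. Hence we may replace $f$ by $f-\Pi_{x+B}f$ in $E[e^Gf\,\tau_x(U-\tilde U)]$.

Lemma 4.7 and the bound $1/\Pi(e^{G_I})\le\Pi(e^{-G_I})$ give
$$e^{G_I}/\Pi(e^{G_I})=1+(1-\Pi)G_I^{\rm odd}+O_\prec(s^2),\qquad G_I^{\rm odd}=O_\prec(s).$$
Thus $\|\tilde U-\Pi U\|_2\prec s\|U\|_2$. The even part of $\tilde U-\Pi U$ has norm $\prec s\|U^{\rm odd}\|_2+s^2\|U\|_2$. Using (3.2) and summing over $x$, we also obtain
$$\mathfrak n(U-\tilde U)\prec\|U\|_2\,L'\,(nL')^{1/2}n^{-1}=\varrho.$$

Write $\tilde U=c_0+c_1Q_{1,L'}+c_2Q_{2,L'}+U'$, where $U'$ is an $L'$-remainder. The function $\Pi U$ is even and $\Phi_{\Pi U}=\Phi_U$. Odd functions have $\Phi=0$. Therefore (3.3) gives
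$$|c_2|\prec\varrho,\qquad\sqrt n\,|c_1|\prec L'\|U^{\rm odd}\|_2+\varrho.$$
The quadratic term costs at most $|c_2|\mathfrak q$. By (5.1), replacing $c_1Q_{1,L'}$ with $c_1\bar\eta_0$ has cost $\prec\varrho$.

By Lemma 5.3, $\|U'\|_2\prec K^{-3/2}\|U\|_2$, so $U'$ satisfies the hypothesis at $L'$. Finally,
$$KL'\|U'^{\,\rm odd}\|_2\prec KL's\|U\|_2=K\varrho\prec n^{-\theta/2}.$$
This completes the reduction. ∎

*Proof of Proposition 5.1.* Apply Lemma 5.4 to the even functions $Q_{2,M}-Q_{2,M'}$ with $M\le M'\le2M$, and sum dyadically. We obtain
$$\mathfrak n(Q_{2,M}-Q_{2,M'})\prec n^{-\theta/2}(1+\mathfrak q)\qquad\text{for all }M,M'\in[R_0,n^{1-2\theta}].\tag{5.2}$$
For $M\ge n^{1-2\theta}$, (5.1) gives $\mathfrak n(Q_{2,M})\prec n^\theta$. Hence $\mathfrak q\prec n^\theta+n^{-\theta/2}\mathfrak q$. This holds for every small $\theta$, so $\mathfrak q\prec1$.

A translate of $q_L$ differs from $Q_{2,L/2}$ by $O(L^{-3/2})$ in $L^2$. By (5.1),
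$$\mathfrak n(q_L-Q_{2,L/2})\prec\sqrt n/L+\sqrt{L/n}.\tag{5.3}$$
This proves the last two assertions.

Choose $M\prec\ell$ with $M\ge R_0\vee\ell$ such that the local part of $V$ is $B_M$-measurable. Let $\bar V$ be the average of $\tau_yV$ over $|y|\le M$. Then $\|\bar V-E\bar V\|_2\le M^{-1/2}[V]$, and likewise for the odd part. Write
$$\bar V=\Phi_V+\Phi_V'Q_{1,2M}+\tfrac12\Phi_V''Q_{2,2M}+U.$$
By (3.3), $|\Phi_V'|\le C[V]$, and $U$ satisfies the hypothesis of Lemma 5.4. By (5.1), both $\mathfrak n(V-\bar V)$ and $\mathfrak n(\Phi_V'(Q_{1,2M}-\bar\eta_0))$ are $\prec n^{-\theta}$. We conclude by Lemma 5.4, (5.2) and (5.3), since $K\ell^{1/2}\le n^{1/4}$. ∎

*Proof of Proposition 5.2.* Assume $\|a\|_\infty=1$. Let $A_x$ be the average of $\bar\eta$ over $[x,x+L)$. Then
$$A_x^2-\Big(\frac{A_x+A_{x+L}}2\Big)^2=\frac1{4L}\sum_{z=x}^{x+L-1}(\eta_z-\eta_{z+L})(3A_x+A_{x+L}).$$
Remove the sites $z$ and $z+L$ from the last factor. After summation against $a_x$, the mean of the removed terms cancels the constants in $q_L-q_{2L}$. Their fluctuation is $O_\prec(\sqrt n/L)$. What remains is
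$$\sum_z(\eta_z-\eta_{z+L})\psi_z,$$
where $\psi_z$ is linear in $\bar\eta$ and does not depend on $\eta_z,\eta_{z+L}$. Directly from its coefficients,
$$\sum_z\|\psi_z\|_4^2\le\frac CL\sum_xa_x^2,\qquad\psi_z=O_\prec(L^{-1/2}),\qquad\psi_z-\psi_{z'}=O_\prec\big(|z-z'|L^{-3/2}+L^{-1}\big).$$
With $s=s_{z,z+L}$, a change of variables gives
$$2E_\mu[f(\eta_z-\eta_{z+L})\psi_z]=E_\mu[(f-f\circ s)(\eta_z-\eta_{z+L})\psi_z]+E_\mu\Big[f(\eta_z-\eta_{z+L})\psi_z\Big(1-\frac{F\circ s}F\Big)\Big].\tag{5.4}$$

Realize $s$ by $2L-1$ adjacent exchanges, each consisting of at most $\kappa$ jumps. Every intermediate configuration arises by translating boundedly many intervals and altering boundedly many sites. Along this path, $G$ and hence $\tilde G$ change by at most $CR_0\|\gamma\|_\infty\le1$. The path argument therefore gives
$$\sum_zE_\mu[(f-f\circ s_{z,z+L})^2]\le CL^2\mathcal D_\mu(f).$$
Since $E_\mu[\psi_z^2]\le C\|\psi_z\|_4^2$, the first terms in (5.4) sum to the first term of the asserted bound.

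For the second terms, Lemma 4.7 gives $1-F\circ s/F=G-G\circ s+O_\prec(\epsilon^2)$. The variables
$$y_z=(\eta_z-\eta_{z+L})(G-G\circ s_{z,z+L})$$
are $O_\prec(\epsilon)$. They are centered under $\nu$ by translation invariance, and depend only on sites within $2R_0$ of $z$ or $z+L$.

Divide the ring into intervals of length $M\asymp n^{0.7}$ and freeze $\psi_z$ on each. The sum of $y_z$ over one interval is $O_\prec(\epsilon\sqrt{M\ell})$. Hence
$$\sum_z\psi_zy_z=O_\prec\Big(n\epsilon L^{-1/2}\big(\sqrt{\ell/M}+M/L+L^{-1/2}\big)\Big)=O_\prec(n^{-0.13}).$$
The errors $O_\prec(\epsilon^2)$ contribute $O_\prec(L^{-1/2})$. Cauchy–Schwarz finishes the proof. ∎

## 6. Almost Invariance

*Proof of Theorem 2.3.* The moment bounds are Lemma 4.7(3). Let $Z=n^2\sum_x\tau_x\mathcal E$. We first prove that, for some $\theta'>0$,
$$\|Z\|_*\prec n^{-\theta'}.\tag{6.1}$$

Take $\phi$ and $V$ from Proposition 4.8. By (3.1),
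$$E\big[e^Gf\,\tau_x\{\mathsf d\phi+r\phi(e^w-1)\}\big]=-E\big[e^G\,\tau_x(r\phi e^w)\,\nabla_xf\big].$$
Thus $V'=V-\sqrt n\,r\phi(e^w-1)$ satisfies $\|Z-Z_1(V')\|_*\prec\lambda^{-3/2}$. Since $w=O_\prec(\epsilon)$ and $\ell^{3/2}\lambda^{-3/2}\asymp n^{1/2}\lambda^{-3/4}$, Proposition 5.1 applies to $V'$. With $X=n^{-1/2}\sum_x\bar\eta_x$, we obtain constants $c_0,c_1,c_2$ such that
$$\|Z-c_0-c_1X-c_2Z_1(q_L)\|_*\prec n^{-\theta'}(1+|c_2|).\tag{6.2}$$
We choose $L\in[n^{0.9},2n^{0.9}]$ so that $L'=2^iL\sim n/8$ for some $i$.

The conservation law forces these constants to be small. Let $f$ be $X^2$ minus its $L^2(\mu)$-projection onto the span of $1$ and $X$. Then $\mathcal L_nf=0$ and $\mathcal D_\mu(f)=0$. By (4.5), $E_\mu[fZ]=O(n^{-k})$ for every $k$. Proposition 5.2, translation invariance and Lemma 4.7(4) give
$$E_\mu[fZ_1(q_L)]=E_\mu[f\,nq_{L'}]+o(1)\to2\chi^2.$$
So (6.2) implies $|c_2|\prec n^{-\theta'}$.

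Since $\mathfrak n(q_L)\prec1$, we may now drop the quadratic term from (6.2) after changing $c_0$. Testing with $c_0+c_1X$ gives $\|c_0+c_1X\|_{L^2(\mu)}\prec n^{-\theta'}$. This proves (6.1).

Subtracting $\Pi_{\mathbb T_n}f$ from $f$ does not change $\mathcal L_nf$. Hence (4.5), (6.1) and (3.2) give
$$|E_\mu[\mathcal L_nf]|\prec n^{1-\theta'}\mathcal D(f)^{1/2}\qquad\text{uniformly in }f.$$
By the Riesz representation theorem, there are edge functions $\psi_x$ with
$$E_\mu[\mathcal L_nf]=-n^2\sum_xE[r_x\psi_x\nabla_xf],\qquad\sum_xE[r_x\psi_x^2]\prec n^{-2-2\theta'}.$$

Let $\mathcal J(\eta,\eta')$ be $\mu(\eta)$ times the rate of $\eta\to\eta'$ under $\mathcal L_n$. For $\eta'=\eta^{x,x+1}$, define
$$\tilde{\mathcal J}(\eta,\eta')=\mathcal J(\eta,\eta')+n^2\nu(\eta)r_x(\eta)\psi_x(\eta)_+,\qquad\tilde{\mathcal J}(\eta',\eta)=\mathcal J(\eta',\eta)+n^2\nu(\eta)r_x(\eta)\psi_x(\eta)_-.$$
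The generator $\tilde{\mathcal L}_n$ with rates $\tilde{\mathcal J}(\eta,\eta')/\mu(\eta)$ satisfies $E_\mu[\tilde{\mathcal L}_nf]=0$ for all $f$. Let $\tilde{\mathbb P}_n$ be its stationary law. Girsanov's formula and $\|F^{-1}\|_\infty\prec1$ give
$$H(\tilde{\mathbb P}_n|\mathbb P_\mu)=T\sum\Big(\tilde{\mathcal J}\log\frac{\tilde{\mathcal J}}{\mathcal J}-\tilde{\mathcal J}+\mathcal J\Big)\le T\sum\frac{(\tilde{\mathcal J}-\mathcal J)^2}{\mathcal J}\prec Tn^{-2\theta'}.\qquad∎$$

We record three consequences.

1. By Pinsker's inequality, $\tilde{\mathbb P}_n$ and $\mathbb P_\mu$ are asymptotically equal in total variation.
2. Let $\mathcal L_n^\dagger$ have rates $\mathcal J(\eta',\eta)/\mu(\eta)$. The same entropy computation compares the time reversal of $\tilde{\mathbb P}_n$ with the $\mathcal L_n^\dagger$-process started from $\mu$.
3. Rates were only increased, so the Dirichlet form of $\tilde{\mathcal L}_n$ dominates $cn^2\mathcal D_\mu$. By (3.4), terms that are $o(1)$ in $\|\cdot\|_*$, uniformly in time, have vanishing time integrals. This holds uniformly on $[0,T]$, in probability, for all these processes.

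## 7. Derivation of the SBE: The Martingale Decomposition

Fix $\varphi\in C^\infty(\mathbb T)$. Put $\varphi_t=\varphi(\cdot-v_nt/n)$ and $a=a(t)=n(\varphi_t(\cdot+1/n)-\varphi_t)$. Since $\sum_xa_x=0$, constants do not contribute to $Z_a$.

Let $\hat g$ be a negligible modification of $\hat g^\ell$ that is local, of range $\prec\ell$, and bounded by $n^{0.01}$. We apply Dynkin's formula to
$$Y_t=\mathcal X_t^n(\varphi)-n^{-3/2}Z_a(\hat g).$$
This differs from $\mathcal X_t^n(\varphi)$ by at most $Cn^{-0.49}$. With $\hat J=1-\hat\xi^\ell$, the bounds (4.1) give
$$\nabla_xY=n^{-3/2}(a_x\tau_x\hat J+e_x),\qquad e_x=\sum_y(a_x-a_y)\nabla_x\tau_y\hat g=O_\prec(n^{-1}).\tag{7.1}$$
In this section, $o(1)$ refers to $\|\cdot\|_*$ and is uniform in time.

**Symmetric part.** By Corollary 4.1, and (R4) applied at each scale,
$$\tfrac12\mathsf d1-S\hat g^\ell=\hat V_\ell+h-\tau_1h,\qquad h=\sum_{L\le\ell}h_L,$$
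where $h_L=O_\prec(L^{-7/2})$ has scale $L$. Thus $[h]+|\Phi_h''|\prec1$.

Pair this identity on $\mathbb Z$ with $\sum_xx\bar\eta_x$. By (3.1), $\chi\Phi_h'=\frac12E[r\hat J]+o(1)$, so $\Phi_h'\to D$. Summation by parts and Proposition 5.1, applied to $n^{-1/2}h$, give
$$n^2SY=\sqrt n\,Z_a(\hat V_\ell+h-\tau_1h)=D\,\mathcal X_t^n(\varphi'')+o(1).\tag{7.2}$$
Here we used $\sqrt nZ_a(\hat V_\ell)=O_\prec(n\ell^{-4})$.

**Asymmetric part.** Up to negligible errors, both $\mathcal L_n$ and $\mathcal L_n^\dagger$ have the form
$$n^2S+\frac{n^{3/2}}2\sum_x\big(\mathsf m_x[\tau_xA\,\nabla_x\,\cdot\,]+\mathsf d_x[\tau_xA'\,\nabla_x\,\cdot\,]\big).$$
For $\mathcal L_n$, $A=\alpha$ and $A'=0$. For $\mathcal L_n^\dagger$,
$$\epsilon A=\sinh w-\epsilon\alpha\cosh w,\qquad\epsilon A'=\cosh w-1-\epsilon\alpha\sinh w.$$
Insert (7.1). The total contribution of the $e_x$ has $\nu$-mean zero by translation invariance, and is $O_\prec(\sqrt{\ell/n})$. The main term is $Z_a(V)$, where $V=\frac12\mathsf m[A\hat J]+\frac12\mathsf d[A'\hat J]$.

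For $\mathcal L_n$, $V=\frac12\mathsf m[\alpha\hat J]$ is even. For $\mathcal L_n^\dagger$,
$$V=\tfrac12\mathsf m[(2\xi^\ell-\alpha)\hat J]+\epsilon\Big(\tfrac12\mathsf m[\zeta^\ell\hat J]-\mathsf d[\xi^\ell(\alpha-\xi^\ell)\hat J]\Big)+O_\prec(\epsilon^2\lambda^{29}),$$
where the first term is even and the second is odd.

In both cases, telescoping over scales gives $[V]\prec1$, and $[V^{\rm odd}]\prec\epsilon\ell^{1/2}$. By Lemma 4.2 and (3.3),
$$\Phi_V'=\pm\mathfrak j'(\rho)+o(n^{-1/2}),\qquad\Phi_V''=\pm\mathfrak j''(\rho)+o(1),$$
with the minus sign for $\mathcal L_n^\dagger$. Proposition 5.1, with $L_*=n^{0.9}$, yields
$$Z_a(V)=\pm\big(\mathfrak j'(\rho)Z_a(\bar\eta_0)+\Lambda Z_a(q_{L_*})\big)+o(1).\tag{7.3}$$
By (2.1), $\partial_tY=-\mathfrak j'(\rho)Z_a(\bar\eta_0)+o(1)$. This cancels the linear term in both directions of time.

Set $\mathcal B_t^{n,L}(\varphi)=\int_0^tZ_{a(s)}(q_L)(\eta(s))\,ds$ and $\mathcal B^n=\mathcal B^{n,L_*}$. Under $\mathbb P_\mu$, (7.2) and (7.3) give
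$$\mathcal X_t^n(\varphi)=\mathcal X_0^n(\varphi)+D\int_0^t\mathcal X_s^n(\varphi'')\,ds+\Lambda\mathcal B_t^n(\varphi)+\mathcal M_t^n(\varphi)+\mathcal R_t^n(\varphi).\tag{7.4}$$
Here $\mathcal M^n(\varphi)$ is the Dynkin martingale of $Y$, and $\sup_{t\le T}|\mathcal R_t^n(\varphi)|\to0$ in probability. The $\mathcal L_n^\dagger$-process, observed in the reversed frame, satisfies (7.4) with $-\Lambda$.

## 8. Tightness

By Mitoma's criterion [M], it suffices to prove tightness for each test function. We treat the terms of (7.4), using whichever of $\mathbb P_\mu$ and $\tilde{\mathbb P}_n$ is convenient. The initial field converges by Lemma 4.7(4).

### 8.1. Martingale Part

The jumps of $\mathcal M^n(\varphi)$ tend to zero uniformly. By (7.1), the time derivative of its predictable bracket is
$$\frac1{2n}\sum_xa_x^2\,\tau_x\mathsf m[\hat J^2]+o(1).$$
By (R2) and Lemma 4.2, this converges in $L^2(\mu)$ to $\sigma\|\varphi'\|_{L^2}^2$, uniformly in time. The bracket thus converges in probability under $\tilde{\mathbb P}_n$, and hence under $\mathbb P_\mu$. By the martingale central limit theorem [JS, Chapter VIII], $\mathcal M^n(\varphi)$ converges to a Brownian motion with variance $2\chi Dt\|\varphi'\|_{L^2}^2$. The same argument applies to $\mathcal L_n^\dagger$.

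### 8.2. Symmetric Part

Under $\tilde{\mathbb P}_n$, $\mathcal X_s^n(\varphi'')$ is bounded in $L^2$. Its time integral is tight by Kolmogorov's criterion.

### 8.3. Asymmetric Part

For $\delta\le1/8$, choose $L_\delta\sim\delta n$ of the form $2^iL$ with $L\in[n^{0.9},2n^{0.9}]$. Sum Proposition 5.2 dyadically, and use the last assertion of Proposition 5.1 and (3.4). This gives
$$\limsup_n\tilde{\mathbb E}_n\sup_{s\le t'\le t}\big|(\mathcal B_{t'}^n-\mathcal B_s^n)(\varphi)-(\mathcal B_{t'}^{n,L_\delta}-\mathcal B_s^{n,L_\delta})(\varphi)\big|^2\le C\delta(t-s)\|\varphi'\|_{L^2}^2.\tag{8.1}$$
For fixed $\delta$, the integrand of $\mathcal B^{n,L_\delta}$ is bounded in $L^2(\mu)$, by Lemma 4.7(3). So $\mathcal B^{n,L_\delta}$ is tight in the uniform topology. By (8.1), so is $\mathcal B^n$.

It follows that $\mathcal X^n$ is tight and has continuous limit points.

## 9. Identification of Limit Points

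Let $(u,\mathcal B,\mathcal M)$ be a limit point of $(\mathcal X^n,\mathcal B^n,\mathcal M^n)$ under $\mathbb P_\mu$. Since $T$ is arbitrary, we may take it to be defined for all times.

By Theorem 2.3 and Lemma 4.7(4), each $u_t$ is a white noise of variance $\chi$. Approximating $\iota_\delta^x$ in $L^2$ by smooth functions, and using the fixed-time moment bounds, shows that $\mathcal B^{n,L_\delta}$ converges jointly to $\mathcal A^\delta$. Hence (8.1) gives
$$\mathbb E\big|(\mathcal B_t-\mathcal B_s)(\varphi)-(\mathcal A_t^\delta-\mathcal A_s^\delta)(\varphi)\big|^2\le C\delta(t-s)\|\varphi'\|_{L^2}^2.$$
Thus $\mathcal A$ exists and equals $\mathcal B$.

The white noise marginals give $\mathbb E|(\mathcal A_t^\delta-\mathcal A_s^\delta)(\varphi)|^2\le C_\varphi(t-s)^2/\delta$. Taking $\delta=\sqrt{t-s}$ for short intervals, we obtain
$$\mathbb E|(\mathcal A_t-\mathcal A_s)(\varphi)|^2\le C_\varphi(t-s)^{3/2}.$$
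So $\mathcal A(\varphi)$ has zero quadratic variation.

A joint limit of martingales with uniformly bounded jumps is a local martingale in the filtration of the joint limit [JS, Section IX.1]. Therefore (7.4) and Section 8.1 give item 3 of Definition 2.4. The decomposition for $\mathcal L_n^\dagger$, together with the comparison of time reversals in Section 6, gives item 4. Hence $u$ is the stationary energy solution.

It remains to change the initial law. Let $\Xi_n=(d\pi_n/d\mu_n)(\eta(0))$. Since $\nu(A)^2\le\mu_n(A)E[F_n^{-1}]$, the condition $\mu_n(A_n)\to0$ implies $\nu(A_n)\to0$, and hence $\pi_n(A_n)\to0$. So $\Xi_n$ is uniformly integrable under $\mathbb P_\mu$.

Include $\Xi_n$ in the joint limit above, and call its limit $\Xi$. It is measurable at time zero. By Lévy's characterization, $\mathcal M$ is therefore independent of $(\Xi,u_0)$. By the uniqueness theorem, $u$ is the Cole–Hopf solution built from $u_0$ and the noise $\mathcal M$.

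Along this subsequence, the law of $\mathcal X^n$ under $\mathbb P_{\pi_n}=\Xi_n\mathbb P_\mu$ converges to the law of $u$ weighted by $\Xi$. This weighting changes the law of $u_0$, but preserves the law of the noise and its independence of $u_0$. The limit is thus the Cole–Hopf solution whose initial law is the limit of $\mathcal X_0^n$ under $\pi_n$. For $\pi_n=\nu_\rho$, that initial law is white noise. This proves Theorem 2.5. ∎
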